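\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb}
\def\R{{\mathbb R}}
\def\Q{{\mathbb Q}}
\def\C{{\mathbb C}}
\def\dbar{\bar\partial}
\def\vol{{\rm vol}}
\def\tU{\widetilde U}
\def\tY{\widetilde Y}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\title[Gromov norms and numerical dimension]{Gromov norms, integrable sections,\\ and numerical dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $U$ be the complement of a simple normal crossings divisor $D$ in a projective manifold $X$. We estimate the Gromov norm on the homology of $U$, in every degree, by the positive intersection numbers of $K_X+D$. In particular, bounded cohomology classes vanish above twice the numerical dimension of $K_X+D$, and if this dimension is zero, then $\pi_1(U)$ is amenable. We also bound the norm of a subvariety by its log canonical degree, with a constant that is independent of $\dim X$. Neither minimal models nor abundance are used.
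\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a complex projective manifold of dimension $n$, let $D$ be a reduced divisor with simple normal crossings, possibly empty, and let $U=X\setminus D$. The \emph{Gromov norm} $\|a\|$ of a class $a\in H_k(U,\R)$ is the infimum of $\sum|r_i|$ over the singular cycles $\sum r_i\sigma_i$ that represent $a$. When $D=0$, the norm of the fundamental class is the simplicial volume of $X$.

Gromov, \cite{Gr}, proved that the norm of a class is at most a dimensional constant times its mass in any metric with Ricci curvature at least $-1$. If $D=0$ and $K_X$ is nef, the Aubin--Yau theorem provides such metrics in classes close to $2\pi c_1(K_X)$. In that case the canonical class thus controls the norm in all degrees.

Without nefness the problem has been studied in top degree. Zhang, \cite{Zh}, asked whether positive simplicial volume forces a complex manifold to be of general type, and Neofytidis--Zhang, \cite{NZ}, proved this for K\"ahler threefolds. Chen--Xiong--Zhang, \cite{CXZ}, ask for a bound of the simplicial volume by the volume of $K_X$. They also point out a difficulty in approximating the singular K\"ahler--Einstein metric with control of the Ricci form. The scalar curvature inequality in \cite{OAI} concerns the top degree as well.

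An estimate in top degree says little about other classes. These need not be represented by subvarieties, and the canonical class of a subvariety is in general much larger than the restriction of $K_X$. Still, one expects that bounded cohomology only sees the base of the logarithmic Iitaka fibration. Indeed, the fundamental groups of its general fibers are conjectured to be virtually nilpotent; this is known for their linear quotients, \cite{CDY}. Together with abundance, this suggests that the norm vanishes above twice the numerical dimension of $K_X+D$. In this paper we prove this unconditionally, in a quantitative form.

Fix a K\"ahler form $\omega$ in an ample class $H$. For a pseudoeffective class $\alpha\in N^1(X)_\R$ let
\[
m_p(\alpha)=\langle\alpha^p\rangle\cdot H^{n-p},\qquad
\nu(\alpha)=\max\{p;\ m_p(\alpha)>0\},
\]
where $\langle\alpha^p\rangle$ is the positive product, see Section~\ref{prelim}. Thus $\nu(\alpha)$ is the numerical dimension in the sense of \cite{BDPP}. Moreover, let
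\[
C_p=\frac{(2\pi)^p}{p!}\sqrt{\frac{(2p)!}{2p+1}}.
\]

\begin{thm}\label{main}
Let $\alpha\in N^1(X)_\R$ be a pseudoeffective class such that $\alpha-(K_X+D)$ is nef.

\noindent (i) If $a\in H_k(U,\R)$, $k\ge1$, is Poincar\'e dual to a closed smooth form $\eta$ with compact support in $U$, then
\begin{equation}\label{alla}
\|a\|\le A_n\sup|\eta|_\omega\,
\big(m_{\lfloor k/2\rfloor}(\alpha)\,m_{\lceil k/2\rceil}(\alpha)\big)^{1/2},
\end{equation}
where $A_n$ only depends on $n$. In particular, if $k>2\nu(\alpha)$, then the Gromov norm vanishes on $H_k(U,\R)$ and the comparison map $H^k_b(U,\R)\to H^k(U,\R)$ is zero.

\noindent (ii) If $Z\subset U$ is a compact irreducible subvariety of dimension $p\geq1$ that is not contained in the non-nef locus of $\alpha$, then its class in $H_{2p}(U,\R)$ satisfies
\begin{equation}\label{delvar}
\|[Z]\|\le C_p\,\vol(\alpha|_Z).
\end{equation}

\noindent (iii) If $\nu(\alpha)=0$, then $\pi_1(U)$ is amenable.
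\end{thm}

The main case is $\alpha=K_X+D$. If this class is not pseudoeffective, one can take $\alpha=K_X+D+tH$ with the least possible $t$. The range in (i) is optimal, as is seen from a product of $\nu$ curves of genus two and an abelian variety.

If $K_X+D$ is nef, then \eqref{delvar} reads $\|[Z]\|\le C_p(K_X+D)^p\cdot Z$ for every $Z$. Unlike the constant obtained from Ricci curvature, $C_p$ does not depend on $n$. The extreme case $Z=X$, $D=0$ of \eqref{delvar} is the inequality from \cite{CXZ} for projective $X$; our concern here is with the lower degrees and with open varieties.

In degree two we get an inequality of Milnor--Wood type between cohomology classes.

\begin{cor}\label{mw}
Assume that $D=0$ and let $\alpha$ be as in Theorem~\ref{main}. If $\beta\in H^2(X,\R)$ is a bounded class, then the classes
$C_1\|\beta\|_\infty\,\alpha\pm\beta^{1,1}$ are pseudoeffective.
\end{cor}

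This applies, e.g., to the Euler class of any action of $\pi_1(X)$ by orientation preserving homeomorphisms of the circle, and to Toledo classes. For representations in Hermitian Lie groups of rank at most two, a sharp numerical inequality on varieties of general type is due to Koziarz--Maubon, \cite{KM}.

\begin{remark}
The questions in \cite{Zh,CXZ} were posed in top degree and for all compact complex manifolds. The formulation in all degrees is ours, and the proof needs $X$ to be algebraic. We do not claim that the constants are optimal: $C_1$ is about $5.13$, whereas the best constant for curves is $2$. Part (iii) is weaker than the virtual nilpotence conjectured in \cite{CDY}.
\end{remark}

The proof is based on sections $s$ of large multiples $mL$ of a class $L$ close to $\alpha$, defined on the universal covering of $U$, such that $|s|^{2/m}$ is integrable. The translates of such a section give a partition of unity whose derivatives are controlled by a positive current in a class close to $\alpha$. Ordinary $L^2$ sections, as in \cite{Ko}, would instead give the class $m\alpha$, with no control of $m$. We lower the exponent from $2$ to $2/m$ in finitely many steps. At each step the section itself is used as a weight, a device that comes from the $L^{2/m}$ extension theorem of Berndtsson--P\u aun, \cite{BP}. The passage from partitions of unity to norms is Gromov's smoothing, \cite{Gr}, in the Hilbert space form of Besson--Courtois--Gallot, \cite{BCG}.

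Sections~\ref{normer} and~\ref{prelim} contain background on Gromov norms and on positive currents. The integrable sections are constructed in Section~\ref{sekt} and the partitions of unity in Section~\ref{part}. In Section~\ref{bevis} we prove Theorem~\ref{main} and Corollary~\ref{mw}.

\section{Gromov norms}\label{normer}

Let $\Gamma=\pi_1(U)$. By a \emph{cocycle} we mean a bounded, alternating, $\Gamma$-invariant cocycle $c\colon\Gamma^{k+1}\to\R$. It induces a class $[c]\in H^k(U,\R)$. By Gromov's mapping theorem the bounded classes $\beta$ are precisely the classes $[c]$, and $\|\beta\|_\infty$ is the infimum of $\|c\|_\infty$ over all $c$ with $[c]=\beta$. By duality,
\begin{equation}\label{dual}
\|a\|=\sup\{|\langle[c],a\rangle|;\ \|c\|_\infty\le1\}.
\end{equation}
See \cite{Gr,Fr} for these facts.

Let $\tU\to U$ be the universal covering, let $h\colon Y\to U$ be a holomorphic map from a complex manifold, and let $\tY=Y\times_U\tU$. A \emph{partition} on $Y$ is a locally finite family $e=(e_\gamma)_{\gamma\in\Gamma}$ of smooth real functions on $\tY$ such that $\sum e_\gamma^2=1$ and $e_{\gamma\gamma'}=e_{\gamma'}\circ\gamma^{-1}$. We consider $e$ as an equivariant map to the unit sphere in $\ell^2(\Gamma)$. The quadratic form and the $(1,1)$-form
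\[
G=4\sum_\gamma(de_\gamma)^2,\qquad
\Theta=4i\sum_\gamma\partial e_\gamma\wedge\dbar e_\gamma
\]
are semipositive and descend to $Y$. If $J$ is the complex structure and $v$ is a real tangent vector, then
\begin{equation}\label{herm}
\Theta(v,Jv)=8|\partial e(v)|^2=\tfrac12\big(G(v,v)+G(Jv,Jv)\big).
\end{equation}

\begin{lma}\label{former}
Let $e$ be a partition on $Y$ and let $c$ be a cocycle of degree $k$. Then $h^*[c]$ is represented by a closed smooth form $\omega_c$ such that
\begin{equation}\label{punkt}
|\omega_c(v_1,\ldots,v_k)|\le\sqrt{\frac{k!}{k+1}}\;\|c\|_\infty\,\big(\det G(v_i,v_j)\big)^{1/2}.
\end{equation}
\end{lma}

\begin{proof}
The functions $p_\gamma=e_\gamma^2$ define an equivariant map from $\tY$ to the simplex spanned by $\Gamma$. The pullback of the Whitney form of $c$,
\[
\omega_c=\sum_{\gamma_0,\ldots,\gamma_k}c(\gamma_0,\ldots,\gamma_k)\,p_{\gamma_0}\,dp_{\gamma_1}\wedge\cdots\wedge dp_{\gamma_k},
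\]
descends to a closed form on $Y$ that represents $h^*[c]$, cf.\ \cite{Du}. Let $\xi_0=e$ and $\xi_i=2de(v_i)$, $1\le i\le k$. Since $c$ is alternating, expansion along the first row shows that
\[
\omega_c(v_1,\ldots,v_k)=\frac1{k+1}\sum c(\gamma_0,\ldots,\gamma_k)\,e_{\gamma_0}\cdots e_{\gamma_k}\det\big(\xi_i(\gamma_j)\big)_{0\le i,j\le k}.
\]
By the Cauchy--Binet formula, the sum of the squares of these determinants is $(k+1)!$ times the Gram determinant of $\xi_0,\ldots,\xi_k$. The latter equals $\det G(v_i,v_j)$, since $\xi_0$ is a unit vector orthogonal to the other $\xi_i$. Now \eqref{punkt} follows from the Cauchy--Schwarz inequality.
\end{proof}

\section{Preliminaries}\label{prelim}

We let $dd^c=(i/2\pi)\partial\dbar$ and describe metrics on $\Q$-line bundles by their local weights. Thus a section $s$ of $mL$ gives the psh (plurisubharmonic) weight $m^{-1}\log|s|^2$ on $L$, and a weight $\psi$ on the canonical bundle gives a measure $e^\psi$. Objects on $U$ and their pullbacks to $\tU$ are denoted by the same symbols.

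For a big class $\alpha$, the positive product $\langle\alpha^p\rangle$ is the class of the non-pluripolar product $\langle T_{\min}^p\rangle$, where $T_{\min}\in\alpha$ is a positive current with minimal singularities. Every closed positive current $T\in\alpha$ satisfies
\begin{equation}\label{massa}
\int_X\langle T^p\rangle\wedge\omega^{n-p}\le m_p(\alpha).
\end{equation}
The number $m_n(\alpha)$ is the volume $\vol(\alpha)$, which depends continuously on $\alpha$. If $\alpha$ is just pseudoeffective, then $m_p(\alpha)$ is the limit of $m_p(\alpha')$ when $\alpha'\to\alpha$ with $\alpha'-\alpha$ ample. See \cite[Section~1]{BEGZ} and \cite{BDPP}. By $\vol(\alpha|_Z)$ we mean the volume of the pullback of $\alpha$ to a resolution of $Z$.

The \emph{non-nef locus} of $\alpha$ is the union of the stable base loci of all $\Q$-divisors $L$ such that $L-\alpha$ is ample. If $\alpha$ is pseudoeffective, it is a countable union of proper subvarieties.

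Products of positive currents with continuous local potentials do not charge proper analytic subsets, and they are continuous under locally uniform convergence of the potentials, \cite{BT}.

We also need the $L^2$ estimate with singular weights, \cite[Th\'eor\`eme~5.1]{De}.

\begin{prop}\label{horm}
Let $(M,\omega_M)$ be a complete K\"ahler manifold, let $A$ be a line bundle on $M$, and let $\psi$ be a psh weight on $A-K_M$ with $dd^c\psi\ge\omega_M/2$. If $v$ is a $\dbar$-closed $A$-valued $(0,1)$-form, then there is a section $u$ with $\dbar u=v$ and
\[
\int_M|u|^2e^{-\psi}\le C\int_M|v|^2_{\omega_M}e^{-\psi},
\]
provided that the right hand side is finite. The constant is independent of $\psi$ and $v$.
\end{prop}

\section{Integrable sections}\label{sekt}

Let $\alpha$ be as in Theorem~\ref{main}. In this section and the next one we fix a $\Q$-divisor $\alpha'$ such that $\alpha'-\alpha$ is ample, a point $x\in U$ outside the non-nef locus of $\alpha$, and a point $\tilde x\in\tU$ above $x$. Choose a rational $0<\delta<1$ so small that $L-\alpha$ is ample, where
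\[
L=\alpha'-\delta D.
\]

Let $\chi_0$ be a smooth strictly psh weight on the ample $\Q$-divisor $\alpha'-K_X-D$. Let $\sigma_i$ be sections that define the components of $D$, let $\sigma=\prod\sigma_i$, and let $\ell_i=-\log\|\sigma_i\|^2$ with respect to smooth metrics, scaled so that the $\ell_i$ are large. Then
\[
\chi=\chi_0+(1-\delta)\log|\sigma|^2-\sum_i\log\ell_i
\]
is a weight on $L-K_X$. On $U$ the form $\omega_P=dd^c\chi$ is a K\"ahler metric of Poincar\'e type. It is complete, it has bounded sectional curvature, and $\omega_P^n$ is comparable to $\omega^n/\prod\|\sigma_i\|^2\ell_i^2$, see \cite{Kob}.

By \cite{Tam} there is therefore a smooth function $r\ge0$ on $\tU$, with bounded gradient and Hessian with respect to $\omega_P$, that differs by a bounded function from the distance to $\tilde x$. By Bishop's volume comparison there is an $N$ such that
\begin{equation}\label{tillvaxt}
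\int_{\tU}e^{-Nr}\omega_P^n<\infty.
\end{equation}
If $\tU$ is compact we take $r=0$.

\begin{prop}\label{integ}
For some $m\ge1$ there is a holomorphic section $s$ of $mL$ on $\tU$ such that $s(\tilde x)\neq0$ and
\[
\int_{\tU}|s|^{2/m}e^{-\chi}<\infty.
\]
\end{prop}

\begin{proof}
Write $L=L_1+A$, where $A$ is an ample $\Q$-divisor and $L_1-\alpha$ is ample. Some multiple of $L_1$ has a section that does not vanish at $x$. Hence $L$ has a psh weight $\phi$ on $X$ that is smooth and strictly psh near $x$. Since $\phi$ is locally bounded from above and $\delta>0$, the measure $\mu=e^{\phi-\chi}$ is at most a constant times $\omega_P^n$. Thus $e^{-Nr}\in L^1(\tU,\mu)$ by \eqref{tillvaxt}.

For a section $s$ of $mL$ on $\tU$, consider the function $f_s=|s|^{2/m}e^{-\phi}$. Let us say that $t\in[1,m]$ is \emph{admissible} if there is a holomorphic $s$ with
\[
s(\tilde x)\ne0,\qquad\int_{\tU}f_s^t\,d\mu<\infty.
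\]
We have to show that $1$ is admissible.

\smallskip
We first choose $m$ so that $m$ is admissible. Let $z$ be coordinates centered at $\tilde x$. Let $\vartheta$ be a cutoff function that is $1$ near $\tilde x$, with support in a small ball where $|z|<1$ and $\phi$ is smooth and strictly psh. If $m$ is large and divisible, then $mL$ is a line bundle and the weight
\[
\psi=(m-1)\phi+\chi+n\vartheta\log|z|^2
\]
on $mL-K_{\tU}$ satisfies $dd^c\psi\ge\omega_P$. Let $\xi$ be a local frame for $mL$ and solve $\dbar u=\dbar(\vartheta\xi)$ by Proposition~\ref{horm}. Since $e^{-\psi}$ is not integrable at $\tilde x$, we have $u(\tilde x)=0$. The section $s=\vartheta\xi-u$ shows that $m$ is admissible, because $f_s^m\,d\mu=|s|^2e^{-(m-1)\phi-\chi}$. From now on $m$ is fixed.

\smallskip
Let $\lambda\ge0$ be a smooth function on $\R$ with $\lambda(\tau)=0$ for $\tau\le0$ and $\lambda(\tau)=\tau$ for $\tau\ge1$, and let $\rho_R=\lambda(r-R)$. There is an $\epsilon>0$ such that $\epsilon\,dd^c\rho_R\le\omega_P/2$ for all $R$. We claim that if $t$ is admissible, then so is every $t'\in[1,t]$ with
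\begin{equation}\label{steg}
1-t'/t\le\epsilon/(Nm).
\end{equation}
Since the right hand side is independent of $t$, the proposition follows from finitely many applications of the claim.

Let $s$ be a section that shows that $t$ is admissible, and consider the weight
\[
\psi=\frac{m-t}{m}\log|s|^2+(t-1)\phi+\chi-\epsilon\rho_R
\]
on $mL-K_{\tU}$. Since $1\le t\le m$, we have $dd^c\psi\ge\omega_P/2$. For any section $s'$ of $mL$,
\begin{equation}\label{vikt}
|s'|^2e^{-\psi}=f_{s'}^m\,f_s^{t-m}\,e^{\epsilon\rho_R}\,d\mu
\end{equation}
outside the zero set of $s$. Let $\vartheta_R$ be a cutoff function that is $1$ where $r\le R-1$ and $0$ where $r\ge R$, with gradient bounded independently of $R$. Notice that $\rho_R=0$ on its support. By Proposition~\ref{horm} and \eqref{vikt} we can solve $\dbar u_R=s\,\dbar\vartheta_R$ with
\[
\int_{\tU}|u_R|^2e^{-\psi}\le C\int_{r\ge R-1}f_s^t\,d\mu,
\]
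and the right hand side tends to $0$ when $R\to\infty$. In a fixed neighborhood of $\tilde x$, for large $R$, the section $u_R$ is holomorphic and $\psi$ is bounded from above independently of $R$. Hence $u_R(\tilde x)\to0$.

Fix $R$ so large that the holomorphic section $s'=\vartheta_Rs-u_R$ does not vanish at $\tilde x$. Since $\rho_R\ge r-R-1$, it follows from \eqref{vikt} that
\[
F:=f_{s'}^m\,f_s^{t-m}\,e^{\epsilon r}\in L^1(\mu).
\]
The numbers
\[
a=\frac{t'}m,\qquad b=\frac{t'(m-t)}{mt},\qquad c=1-\frac{t'}t
\]
are nonnegative and have sum $1$. Moreover $Nc\le\epsilon a$, by \eqref{steg} and since $t'\ge1$. Therefore, almost everywhere,
\[
f_{s'}^{t'}=F^a\,(f_s^t)^b\,e^{-\epsilon ar}\le F^a\,(f_s^t)^b\,(e^{-Nr})^c.
\]
By H\"older's inequality this is integrable, which proves the claim.
\end{proof}

\section{Partitions of unity}\label{part}

Let $s$ be as in Proposition~\ref{integ} and let $s_\gamma=s\circ\gamma^{-1}$. The translates of a small ball in $\tU$ are disjoint, and $|s_\gamma|^{2/m}$ is psh in a local frame. By the submean value inequality each point thus has a neighborhood $B$ such that
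\begin{equation}\label{normal}
\sum_\gamma\sup_B|s_\gamma|^{2/m}<\infty.
\end{equation}
Choose numbers $t_\gamma>0$ with sum $1$ and define psh weights on $L$ by
\[
\varphi_\gamma=\frac1m\log\sum_{\gamma'}t_{\gamma'}^m|s_{\gamma\gamma'}|^2,\qquad
\Phi=\log\sum_\gamma e^{\varphi_\gamma}.
\]
Since
\begin{equation}\label{subadd}
e^{\varphi_\gamma}\le\sum_{\gamma'}t_{\gamma'}|s_{\gamma\gamma'}|^{2/m},
\end{equation}
the series for $e^\Phi$ converges locally uniformly. The weight $\Phi$ is $\Gamma$-invariant, and so it descends to $U$.

\begin{lma}\label{utvidg}
The current $dd^c\Phi$ on $U$ is the restriction of a closed positive current $T$ on $X$ in the class $\alpha'$.
\end{lma}

\begin{proof}
By \eqref{subadd}, $\int_Ue^{\Phi-\chi}\le\int_{\tU}|s|^{2/m}e^{-\chi}<\infty$. Take local coordinates such that $\sigma=z_1\cdots z_l$. There $e^{-\chi}$ is at least a constant times $|\sigma|^{2\delta-2}$. Apply the submean value inequality on the polydisc with center $z$, radii $|z_i|/2$ for $i\le l$, and fixed radii for $i>l$. This gives $e^{\Phi(z)}\le C|\sigma(z)|^{-2\delta}$. Hence $\Phi+\delta\log|\sigma|^2$ extends across $D$ as a psh weight on $L+\delta D=\alpha'$.
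\end{proof}

The $s_\gamma$ generate a coherent $\Gamma$-invariant ideal sheaf, which descends to an ideal sheaf $\mathcal J$ on $U$ that is trivial at $x$. Let us call a holomorphic map $h\colon Y\to U$ \emph{principalizing} if $\mathcal J\cdot\mathcal O_Y$ is invertible. For such a map we have, locally on $\tY$,
\[
h^*s_\gamma=s^0s'_\gamma,
\]
where the $s'_\gamma$ are holomorphic without common zeros. By the maximum principle, on discs whose boundaries avoid $\{s^0=0\}$, the $s'_\gamma$ also satisfy \eqref{normal}. Therefore
\[
h^*\varphi_\gamma=m^{-1}\log|s^0|^2+\varphi'_\gamma,
\]
where each $\varphi'_\gamma$ is smooth and psh, and $\sum e^{\varphi'_\gamma}$ converges locally uniformly. Thus $\Phi'=\log\sum e^{\varphi'_\gamma}$ is continuous and psh. The current $S=dd^c\Phi'$ is globally defined on $Y$, and
\begin{equation}\label{uppdel}
h^*T=m^{-1}[s^0=0]+S.
\end{equation}

\begin{prop}\label{domin}
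Let $h\colon Y\to U$ be principalizing. There is a sequence of partitions on $Y$ whose forms $\Theta_j$ satisfy
\begin{equation}\label{dom}
\limsup_j\int_K\Theta_j^p\wedge\Omega\le(2\pi)^p\int_KS^p\wedge\Omega
\end{equation}
for all $p$, all compact sets $K\subset Y$, and all products $\Omega$ of $\dim Y-p$ smooth semipositive $(1,1)$-forms.
\end{prop}

\begin{proof}
Let $b\ge0$ be a smooth function on $\tY$ whose translates $b_\gamma=b\circ\gamma^{-1}$ form a locally finite partition of unity. Exhaust $\Gamma$ by finite sets $E_j$ that contain the identity, and let
\[
\kappa_\gamma=\sum_{\gamma'\in E_j}b_{\gamma\gamma'},\qquad
w_\gamma=\kappa_\gamma e^{\varphi'_\gamma/2},\qquad e=w/|w|.
\]
Since $\kappa_\gamma\ge b_\gamma$, the vector $w$ is nowhere zero. A change of frame or of $s^0$ multiplies all $w_\gamma$ by the same positive function. Hence $e$ is a partition.

For a finite set $E\subset\Gamma$ let $\Phi'_E=\log\sum_{\gamma\in E}e^{\varphi'_\gamma}$. The Levi form of $\Phi'_E$ is the mean of the Levi forms of the $\varphi'_\gamma$ plus the variance of the $\partial\varphi'_\gamma$, with respect to the probabilities $e^{\varphi'_\gamma-\Phi'_E}$. Since the $\varphi'_\gamma$ are psh and $\Phi'_E\le\Phi'$,
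\begin{equation}\label{varians}
2\min_{a\in\C}\sum_{\gamma\in E}e^{\varphi'_\gamma-\Phi'}|\partial\varphi'_\gamma(v)-a|^2\le2\pi\,dd^c\Phi'_E(v,Jv).
\end{equation}
On the other hand, $|w|\,|\partial e(v)|=\min_a|\partial w(v)-aw/2|$, and
\[
\partial w_\gamma(v)-aw_\gamma/2=e^{\varphi'_\gamma/2}\Big(\tfrac12\kappa_\gamma\big(\partial\varphi'_\gamma(v)-a\big)+\partial\kappa_\gamma(v)\Big).
\]
Consider a small relatively compact open set $B\subset\tY$, and assume that $E$ contains the finitely many $\gamma$ for which $\kappa_\gamma$ is not identically zero on $B$. Since $0\le\kappa_\gamma\le1$, it follows from \eqref{herm} and \eqref{varians} that
\[
\Theta_j(v,Jv)^{1/2}\le\frac{e^{\Phi'/2}}{|w|}\bigg(\big(2\pi\,dd^c\Phi'_E(v,Jv)\big)^{1/2}+\Big(8\sum_\gamma e^{\varphi'_\gamma-\Phi'}|\partial\kappa_\gamma(v)|^2\Big)^{1/2}\bigg)
\]
on $B$.

For each fixed $\gamma$ we have $\kappa_\gamma=1$ on $B$ when $j$ is large. Moreover, $|d\kappa_\gamma|\le\sum_{\gamma'}|db_{\gamma'}|$ for all $\gamma$ and $j$. Since $\sum e^{\varphi'_\gamma}$ converges uniformly, the factor $e^{\Phi'/2}/|w|$ tends to $1$ and the last sum tends to $0$, uniformly for unit vectors $v$ over $B$. Thus, for a fixed Hermitian form $\omega_Y$, there are $\epsilon_j\to0$, independent of $E$, such that
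\[
\Theta_j\le(2\pi+\epsilon_j)\,dd^c\Phi'_E+\epsilon_j\omega_Y
\]
on $B$. This is an inequality between smooth semipositive forms, so we can take $p$th powers and multiply by $\Omega$. When $E$ increases to $\Gamma$, $\Phi'_E\to\Phi'$ uniformly, and we get
\[
\Theta_j^p\wedge\Omega\le\big((2\pi+\epsilon_j)S+\epsilon_j\omega_Y\big)^p\wedge\Omega
\]
as measures on $B$. The images of finitely many sets $B$ cover $K$, and all powers of $S$ have locally finite mass. Hence \eqref{dom} follows.
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{bevis}

We keep the notation from Sections~\ref{sekt} and~\ref{part}. Let $U_0\Subset U$ be a connected open set. By Hironaka's theorem, see \cite{Wl}, there is a principalizing proper modification $h\colon Y\to U_0$ that is an isomorphism outside the zero set of $\mathcal J$. The current $S^p$ has no mass on $\{s^0=0\}$, and outside this set $S=h^*T$. In view of \eqref{massa}, the partitions in Proposition~\ref{domin} thus satisfy
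\begin{equation}\label{total}
\limsup_j\int_K\Theta_j^p\wedge h^*\omega^{n-p}\le(2\pi)^p\,m_p(\alpha')
\end{equation}
for each compact $K\subset Y$.

\begin{proof}[Proof of (i)]
Choose $U_0$ so that it contains the support of $\eta$, and let $K$ be the preimage of this support in $Y$. Let $c$ be a cocycle with $\|c\|_\infty\le1$, and let $\omega_c$ be the form from Lemma~\ref{former} for the $j$th partition. Then
\[
|\langle[c],a\rangle|=\Big|\int_K\omega_c\wedge h^*\eta\Big|.
\]
At a point where $h$ is a local isomorphism, diagonalize $\Theta_j$ with respect to $h^*\omega$, with eigenvalues $\lambda_1\ge\cdots\ge\lambda_n$ and a real orthonormal basis $v_1,Jv_1,\ldots,v_n,Jv_n$. By \eqref{herm}, both $G(v_i,v_i)$ and $G(Jv_i,Jv_i)$ are at most $2\lambda_i$. Let $p=\lfloor k/2\rfloor$ and $q=\lceil k/2\rceil$. By \eqref{punkt} and Hadamard's inequality, each coefficient of $\omega_c$ in this basis is at most a dimensional constant times $(\lambda_1\cdots\lambda_p)^{1/2}(\lambda_1\cdots\lambda_q)^{1/2}$. By the Cauchy--Schwarz inequality,
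\[
|\langle[c],a\rangle|\le A'_n\sup|\eta|_\omega\Big(\int_K\Theta_j^p\wedge h^*\omega^{n-p}\Big)^{1/2}\Big(\int_K\Theta_j^q\wedge h^*\omega^{n-q}\Big)^{1/2}.
\]
Let $j\to\infty$ and use \eqref{total}, and then let $\alpha'\to\alpha$. In view of \eqref{dual} we obtain \eqref{alla}.

If $k>2\nu(\alpha)$, then $q>\nu(\alpha)$, so that $m_q(\alpha)=0$. Every class in $H_k(U,\R)$ is dual to some $\eta$, and hence has norm zero. By \eqref{dual} each bounded class of degree $k$ is then zero.
\end{proof}

\begin{proof}[Proof of (ii)]
Choose the point $x$ on $Z$. Then $\mathcal J$ does not vanish identically on $Z$, so there is a projective resolution $h\colon Y\to Z$ that is principalizing as a map to $U$. The quadratic forms $G$ and $G(J\cdot,J\cdot)$ have the same determinant. By \eqref{herm} and the concavity of $\log\det$, the volume element of $G$ is therefore at most $\Theta_j^p/p!$. If $\|c\|_\infty\le1$, Lemma~\ref{former} and Proposition~\ref{domin} give
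\[
|\langle[c],[Z]\rangle|\le\sqrt{\frac{(2p)!}{2p+1}}\ \limsup_j\int_Y\frac{\Theta_j^p}{p!}\le C_p\int_YS^p.
\]
By \eqref{uppdel}, $S^p$ is the non-pluripolar product of $h^*T$. Its mass is at most $\vol(h^*\alpha')$, by \eqref{massa} applied on $Y$. Now let $\alpha'\to\alpha$ and use \eqref{dual}.
\end{proof}

\begin{proof}[Proof of (iii)]
Let $\gamma_1,\ldots,\gamma_l\in\Gamma$. Fix a small ball $B\subset\tU$ and a connected, smoothly bounded open set $W\Subset\tU$ that contains $B$ and all $\gamma_iB$. Choose $U_0$ so that it contains the image of $\overline W$.

A partition on $Y$ gives a map $e$ from $W$ to the unit sphere in $\ell^2(\Gamma)$ that is defined and smooth outside a proper analytic subset. Since $m_1(\alpha)=0$, it follows from \eqref{total} that $\int_W|de|^2\omega^n$ is as small as we like for suitable $\alpha'$ and $j$. A proper analytic subset is removable for the Sobolev space $W^{1,2}$. By the Poincar\'e inequality on the fixed set $W$, the map $e$ is thus arbitrarily close in $L^2(W)$ to its mean value $\bar e\in\ell^2(\Gamma)$.

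Since $|e|=1$ and $e(\gamma_iy)=\gamma_i\cdot e(y)$ for almost all $y\in B$, the norm $|\bar e|$ is close to $1$ and all $|\gamma_i\cdot\bar e-\bar e|$ are small. Hence the regular representation has almost invariant vectors. By Hulanicki's criterion, see \cite[Appendix~G]{BHV}, $\Gamma$ is amenable.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{mw}]
By Witt Nystr\"om's theorem, \cite{WN}, a real $(1,1)$-class on the projective manifold $X$ is pseudoeffective if its pullback to each smooth modification $X'$ has nonnegative intersection with each product of $n-1$ K\"ahler forms on $X'$. Take a principalizing modification $h\colon Y\to X$ that dominates $X'$, and let $\Omega$ be the pullback to $Y$ of such a product.

Let $c$ be a cocycle with $[c]=\beta$. By \eqref{punkt} and \eqref{herm},
\[
\pm\omega_c^{1,1}\le\sqrt{2/3}\;\|c\|_\infty\,\Theta_j.
\]
From Proposition~\ref{domin} and \eqref{uppdel} we conclude that
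\[
|h^*\beta^{1,1}\cdot\Omega|=\Big|\int_Y\omega_c\wedge\Omega\Big|\le C_1\|c\|_\infty\int_YS\wedge\Omega\le C_1\|c\|_\infty\,h^*\alpha'\cdot\Omega.
\]
The outer terms only depend on the data on $X'$. It remains to let $\alpha'\to\alpha$ and take the infimum over $c$.
\end{proof}

\end{document}
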